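\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wo}{\widehat\omega}
\newcommand{\uL}{\underline{L}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Dlow}{\partial\D_{\rm low}}

\title[Quasilinear wave systems with several metrics]{Global existence for systems of quasilinear wave equations with several metrics beyond the null condition}
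\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study systems $g_I^{\alpha\beta}(u)\pa_\alpha\pa_\beta u^I=F^I(u,\pa u)$ in which each component propagates in its own metric. The metrics reduce to the Minkowski metric at $u=0$, and the semilinear terms satisfy the null condition. In three space dimensions, we show that small $C_c^\infty$ data give global solutions, with no further assumption on the metrics. Lindblad's theorem is the case of one common metric. In two space dimensions, we obtain the same conclusion for cubic nonlinearities when every metric satisfies the sign condition recently found by Yu for a scalar equation. The light cones of the different components can cross each other, and there is no common optical function on which to base a weighted energy. We instead estimate the linearized system in the Lagrangian coordinates of each metric separately. The main tool is an $L^\infty$ bound for a one-dimensional Klein--Gordon equation that is uniform in the mass.
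\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$. This paper concerns the system of quasilinear wave equations
\begin{equation}\label{qwe}
\wt\Box_Iu^I:=g_I^{\alpha\beta}(u)\pa_\alpha\pa_\beta u^I=F^I:=\sum_{J,K}f^{I,\alpha\beta}_{JK}(u)\pa_\alpha u^J\pa_\beta u^K,\qquad I=1,\dots,M,
\end{equation}
for $u=(u^1,\dots,u^M)$ on $\R^{1+d}$, with data
\begin{equation}\label{init}
(u,u_t)|_{t=0}=(\eps u_0,\eps u_1),\qquad u_0,u_1\in C_c^\infty(\R^d;\R^M).
\end{equation}
Repeated Greek indices are summed from $0$ to $d$, with $\pa_0=\pa_t$. There is no summation over $I$. The coefficients are smooth near $u=0$, each $g_I$ is symmetric, and $g_I(0)=m={\rm diag}(-1,1,\dots,1)$. We put
\[
n=\frac{d-1}{2},\qquad p=\frac1n,\qquad h_I=g_I-m,\qquad \wo=(-1,\omega)\quad\text{for }\omega\in\Sph .
\]
Free waves decay like $t^{-n}$, so nonlinearities of degree $p+1$ are critical. Our standing assumptions are
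\begin{equation}\label{asu}
h_I(u)=O(|u|^p),\qquad f(u)=O(|u|^{p-1}),\qquad f^{I,\alpha\beta}_{JK}(u)\wo_\alpha\wo_\beta=O(|u|^p)\quad\text{for all }\omega .
\end{equation}
The first two are automatic for $d=3$, and for $d=2$ they make the nonlinearity cubic. The third is the null condition for the leading part of $F$. No null condition is imposed on the quasilinear terms. We write $G_I(\omega,u)$ for the part of degree $p$ in the Taylor expansion of $h_I^{\alpha\beta}(u)\wo_\alpha\wo_\beta$ in $u$.

For $d=3$ and $F=0$, Lindblad \cite{Li08} proved global existence for small $\eps$ when $g_1=\dots=g_M$. Here we prove it for arbitrary $g_1,\dots,g_M$. For $d=2$ we prove it under the sign condition
\begin{equation}\label{sign}
G_I(\omega,\xi)\geq0\qquad\text{for all }I,\ \omega\in\mathbb{S}^1,\ \xi\in\R^M,
\end{equation}
which Yu \cite{Yu26} introduced in the case $M=1$, $F=0$. The simplest new examples are
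\begin{equation}\label{example}
\pa_t^2\phi=(1+\psi^p)\Delta\phi,\qquad \pa_t^2\psi=(1+\phi^p)\Delta\psi .
\end{equation}
As far as we know, small data global existence for \eqref{example} was open in both dimensions.

\subsection{Background}
In three space dimensions, quadratic terms can make small solutions blow up \cite{Jo81}, while the null condition of Christodoulou \cite{Ch86} and Klainerman \cite{Kl86} ensures global existence. Terms of the form $u\pa^2u$ generally violate the null condition. Lindblad \cite{Li92} observed that H\"ormander's asymptotic equation (see \cite{Ho97}) for such terms is nevertheless globally solvable, and he proved global existence for radial solutions of $u_{tt}=c(u)^2\Delta u$. Alinhac \cite{Al03} removed the symmetry assumption. Lindblad \cite{Li08} then treated $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$, with $u$ allowed to be vector-valued. These solutions do not behave like free waves; see \cite{Al03,DP20,Yu21}.

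Lindblad and Rodnianski \cite{LR03,LR10} turned the solvability of the asymptotic system into the \emph{weak null condition}, and raised the question of whether it implies global existence. They proved global existence for the Einstein equations in wave coordinates. Keir \cite{Ke18,Ke19} obtained it for large classes of quasilinear systems with weakly null semilinear terms. In all of these theorems, the components of the unknown share one metric.

Different principal parts have been allowed when the quasilinear terms depend only on derivatives and satisfy null conditions. See \cite{Yo00} for systems with distinct constant speeds, and \cite{HY} for a system with weakly null semilinear terms. For general systems whose coefficients depend on $u$ itself, Metcalfe and Rhoads \cite{MR23} proved an almost global existence theorem. The system \eqref{qwe} contains every diagonal quadratic term of the form $u^J\pa^2u^I$. Theorem~\ref{thm:3d} below therefore answers the question of Lindblad and Rodnianski for this whole class.

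In two space dimensions, global existence under null conditions goes back to Alinhac \cite{Al01} and earlier work; see \cite{Yu26} for the history. Yu \cite{Yu26} recently proved it for a scalar equation with leading nonlinearity $u^2\pa^2u$ under the sign condition. His paper is the starting point of ours.

\subsection{The geometric reduced system}\label{sec:reduced}
The discussion in this subsection is formal and serves only as motivation. Put $r=|x|$, $\omega=x/r$, $\rho=t-r$ and $s=\eps^p\ln t$. The ansatz $u\approx\eps r^{-n}V(s,\rho,\omega)$ gives
\begin{equation}\label{asym}
2V^I_{s\rho}=G_I(\omega,V)V^I_{\rho\rho},
\end{equation}
where $V$ vanishes for $\rho$ below a constant. Yu showed in \cite{Yu26} that his geometric reduced system \cite{Yu21} is the Lagrangian form of the asymptotic equation. For \eqref{asym} there is one Lagrangian flow for each component:
\[
\pa_sY_I=-\tfrac12G_I\big(\omega,V(s,Y_I,\omega)\big),\qquad Y_I(0,q,\omega)=q,\qquad \kappa_I:=\pa_qY_I .
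\]
With $A^I=V^I_\rho|_{s=0}$, we find
\begin{equation}\label{invariants}
V^I_\rho(s,Y_I,\omega)=A^I(q,\omega),\qquad \kappa_I\,V^I_{\rho\rho}(s,Y_I,\omega)=\pa_qA^I(q,\omega).
\end{equation}
For $d=3$, the first identity bounds $\pa_s\ln\kappa_I$, so characteristics of the same family do not meet. For $d=2$, one also needs a bound for $V$. As in \cite{Yu26}, the sign condition provides it: each $Y_I$ is nonincreasing in $s$, so the support of $V_\rho$ stays in a fixed interval.

The Jacobians $\kappa_I$ can decay exponentially in $s$, in which case $V_{\rho\rho}^I$ grows exponentially. This is the main difficulty, because the linearization of \eqref{qwe} contains the potential
\begin{equation}\label{def:W}
W^I_J=\frac{\pa g_I^{\alpha\beta}}{\pa u^J}(u)\,\pa_\alpha\pa_\beta u^I,\qquad (W\phi)^I=\sum_JW^I_J\phi^J .
\end{equation}
Its size is $\eps^pt^{-1}\kappa_I^{-1}$, which is too large for Gronwall's inequality. With one metric, Alinhac and Lindblad control $W\phi$ by a Poincar\'e inequality with a weight built from the label $q$. Yu's idea is to put the Jacobian $\kappa$ itself into the norm, where it cancels the factor $\kappa^{-1}$ in the potential. The price is a one-sided bound for $\pa_q\ln\kappa$.

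With several metrics, neither argument closes as it stands. The term $W^I_J\phi^J$ must be measured with the weight of $g_I$, whereas $\phi^J$ is controlled with the weight of $g_J$. These weights are only comparable up to $t^{C\eps^p}$, which is the very loss one wants to avoid. Moreover, by \eqref{invariants}, the equation for $\pa_q\ln\kappa_I$ contains the uncontrolled ratios $\kappa_I/\kappa_J$.

We keep the Jacobian in the norm, but change the norm. The source $S$ of the $I$-th equation will be measured by $\int\norm{\kappa_IS}\,dq$, with an $L^2$ norm in $\ln t$ inside. This expression does not depend on how the characteristics are labeled, and it leads to an estimate in which $\kappa_I$ is never differentiated in $q$. The solution will be measured by a supremum in $\rho$, which is the same for all families.

\subsection{The main theorems}
The reflection $(t,x)\mapsto(-t,-x)$ preserves \eqref{qwe}, so it is enough to consider $t\geq0$. Let $Z$ stand for a translation, a rotation, a Lorentz boost or the scaling vector field, and let $Z^{\leq k}$ stand for the products of at most $k$ of them.

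\begin{thm}\label{thm:3d}
Let $d=3$, assume \eqref{asu}, and fix $u_0,u_1\in C_c^\infty$ and an integer $N_0\geq0$. There is $\eps_0>0$ such that, for $0<\eps<\eps_0$, the problem \eqref{qwe}--\eqref{init} has a smooth solution for all $t\geq0$. It satisfies
\begin{align}
\norm{\pa Z^{\leq N_0}u(t)}_{L^2}+(1+t)^n\norm{Z^{\leq N_0}u(t)}_{L^\infty}&\leq C\eps(1+t)^{C\eps^p},\label{main1}\\
(1+t)^n\norm{\pa u(t)}_{L^\infty}&\leq C\eps.\label{main2}
\end{align}
The constants $\eps_0$ and $C$ depend only on the coefficients, on $u_0,u_1$, and on $N_0$.
\end{thm}

\begin{thm}\label{thm:2d}
Let $d=2$, and assume \eqref{asu} and \eqref{sign}. Then all conclusions of Theorem~\ref{thm:3d} hold, now with $n=\frac12$ and $p=2$.
\end{thm}

\begin{rmk}
The global existence theorems of \cite{Li08} and \cite{Yu26} for $C_c^\infty$ data are special cases. Neither theorem is used in the proof.
\end{rmk}

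\begin{rmk}
The proof also recovers the first identity in \eqref{invariants}. The quantity $\pa_r(r^nu^I)$ has a limit along each radial characteristic of $g_I$; see Remark~\ref{rmk:limit}.
\end{rmk}

\begin{rmk}
By John's examples \cite{Jo81}, Theorem~\ref{thm:3d} fails if the null condition on $F$ is simply dropped, or if the metrics may depend arbitrarily on $\pa u$. We do not treat nondiagonal principal parts, or metrics with different light cones at $u=0$.
\end{rmk}

\subsection{Proof sketch and paper organization}
The two theorems are proved together. Section~\ref{sec:prelim} collects the basic tools, and Section~\ref{sec:boot} sets up a bootstrap argument with pointwise assumptions. As in \cite{Li08,Yu26}, we commute only with the Minkowski vector fields, and we count translations separately from the other fields.

In Section~\ref{sec:lower}, we construct a label $q_I$ for each metric and prove that $|\pa h_I|\lesssim\eps^pt^{-1}$ and $|W^I_J|\lesssim\eps^pt^{-1}q_I^{-3/2}|\pa_rq_I|$. The arguments are those of \cite{Li08,Yu26}, applied to each family. This is the only place where \eqref{sign} enters.

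Section~\ref{sec:linear} contains the main new estimate, Proposition~\ref{prop:linear}: solutions of $\wt\Box_I\phi^I+(W\phi)^I=0$ grow at most like $t^\gamma$ in energy, with $\gamma$ as small as we wish. On a time interval $[T,T^2]$, we freeze the coefficients in angular sectors of width $T^{-1/4}$ and expand in spherical harmonics. Each harmonic solves a one-dimensional Klein--Gordon system whose mass can be arbitrarily large. We split its source into pieces carried by single characteristics, and estimate each piece with a multiplier centered on its own characteristic. The multiplier is a weighted scaling field. It is related to the $r^p$ method of Dafermos and Rodnianski \cite{DR10}, which was combined with ghost weights in \cite{MR23}.

In Section~\ref{sec:higher}, we prove higher-order pointwise bounds. We use $L^1$ norms in $r$, in the spirit of John's work on one-dimensional systems \cite{Jo74}, because $\int|W|\,dr\lesssim\eps^pt^{-1}$ holds with no loss. Section~\ref{sec:end} closes the bootstrap argument.

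\section{Preliminaries}\label{sec:prelim}

\subsection{Convention}
Dividing the $I$-th equation by $-g_I^{00}$ preserves \eqref{asu} and $G_I$, so we assume $g_I^{00}=-1$. After a dilation and a time translation, the data are given at $t=2$ and supported in $\{r\leq1\}$. By finite speed of propagation, $u$ then vanishes where
\[
\rho:=t-r\leq1 .
\]
A function on $[t_1,t_2]\times\R^d$, with $t_1\geq2$, is called \emph{admissible} if it is smooth and vanishes for $\rho\leq1$. Pointwise estimates are always stated in the region $1\leq\rho\leq t$.

We write $\norm{\cdot}$ for the norm of $L^2(\R^d)$, and $A\lesssim B$ for $A\leq CB$. When a symbol denotes a finite family of functions, its absolute value or norm is summed over the family.

\subsection{Commuting vector fields}
Let $\Gamma$ be one of the homogeneous fields $x_i\pa_j-x_j\pa_i$, $t\pa_i+x_i\pa_t$, $t\pa_t+r\pa_r$. Thus $Z$ is a $\Gamma$ or a $\pa$. The commutator $[\Gamma,\pa]$ is a constant combination of translations, and $\Box\Gamma=(\Gamma+c_\Gamma)\Box$ with a constant $c_\Gamma$, where $\Box=-\pa_t^2+\Delta$. The tangential derivatives are $\pb_\alpha=\pa_\alpha+\wo_\alpha\pa_t$. We use the standard inequalities (see \cite{Ho97,Li08})
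\begin{equation}\label{Zest}
\rho|\pa\phi|+t|\pb\phi|\lesssim|\Gamma\phi|,\qquad \rho^k|\pa^k\phi|\lesssim|Z^{\leq k}\phi| .
\end{equation}
For admissible $\phi$, writing $\rho^{-2}=\pa_r\rho^{-1}$ and integrating by parts gives Hardy's inequality
\begin{equation}\label{hardy}
\norm{\rho^{-1}\phi}\leq2\norm{\pa_r\phi}.
\end{equation}
We also need the following case of H\"ormander's $L^1$--$L^\infty$ estimate.

\begin{lem}[\cite{Ho88}]\label{lem:horm}
Let $d\in\{2,3\}$. If $\phi$ is admissible on $[2,t]\times\R^d$ and vanishes near time $2$, then
\[
t^n|\phi(t,x)|\lesssim\int_2^t\tau^{-n}\norm{Z^{\leq2}\Box\phi(\tau)}_{L^1(\R^d)}\,d\tau .
\]
\end{lem}

Write $u_{j,k}=\pa^j\Gamma^ku$, and call $j+k$ its \emph{order}. Every $Z^{\leq N}u$ is a linear combination of the $u_{j,k}$ of order at most $N$. We define
\[
(j',k')\prec(j,k)\quad\Longleftrightarrow\quad j'+k'\leq j+k\ \text{ and }\ j'+2k'<j+2k .
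\]

\begin{lem}\label{lem:comm}
Let $u$ solve \eqref{qwe} with $|u|$ small, and let $W$ be given by \eqref{def:W}. Then
\begin{equation}\label{comm}
\big|\wt\Box_Iu^I_{j,k}+1_{j+k>0}(Wu_{j,k})^I\big|\lesssim|\pa^j\Gamma^{\leq k}F|+1_{j>0}|\pa h_I||\pa u_{j,k}|+R_{j,k}.
\end{equation}
Here $R_{j,k}$ is a finite sum of products
\begin{equation}\label{regular}
|u_{j_1,k_1}|\cdots|u_{j_l,k_l}|\,|\pa u_{j_0+1,k_0}|,\qquad l\geq p,\quad\sum_{i=0}^lj_i=j,\quad\sum_{i=0}^lk_i\leq k,
\end{equation}
in which $(j_0+1,k_0)\prec(j,k)$ and $(j_i,k_i)\prec(j,k)$ for $i\geq1$.
\end{lem}

\begin{proof}
We may assume $j+k>0$. Commute $\pa^j\Gamma^k$ through $\Box u^I=F^I-h_I^{\alpha\beta}\pa_\alpha\pa_\beta u^I$. This expresses $\wt\Box_Iu^I_{j,k}$ as a linear combination of $\pa^j\Gamma^{\leq k}F^I$ and of the terms
\[
(\pa^{j-j_0}\Gamma^{k'}h_I)\,\pa^2u^I_{j_0,k_0},\qquad j_0\leq j,\quad k'+k_0\leq k,\quad(j_0,k_0)\neq(j,k).
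\]
By the chain rule, the first factor is a sum of terms $h_I^{(l)}(u)u_{j_1,k_1}\cdots u_{j_l,k_l}$. If $l<p$, the bound $|h_I^{(l)}(u)|\lesssim|u|^{p-l}$ supplies the missing factors. The relation $(j_i,k_i)\prec(j,k)$ fails only if all the vector fields fall on one copy of $u$ inside $h_I$. These terms add up to $-(Wu_{j,k})^I$. The relation $(j_0+1,k_0)\prec(j,k)$ fails only if $(j_0,k_0)=(j-1,k)$. These terms are $O(|\pa h_I||\pa u_{j,k}|)$.
\end{proof}

\subsection{The wave operator in a null frame}
Let $L=\pa_t+\pa_r$ and $\uL=\pa_t-\pa_r$, and let $\Delta_\omega$ be the Laplacian on $\Sph$. Since $L$ and $r^{-1}\nabla_\omega$ are combinations of the $\pb_\alpha$ with coefficients depending smoothly on $\omega$, we have
\begin{equation}\label{tang}
|L\phi|+r^{-1}|\nabla_\omega\phi|\lesssim|\pb\phi|,\qquad r^{-2}|\Delta_\omega\phi|\lesssim|\pb\pa\phi|+r^{-1}|\pa\phi| .
\end{equation}
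For $r\geq t/2$, \eqref{Zest} also gives
\begin{equation}\label{recover}
t^n|\pa\phi|\lesssim|\pa_r(r^n\phi)|+t^{n-1}|Z^{\leq1}\phi| .
\end{equation}
To a metric $m+h_I$ we associate
\begin{equation}\label{def:L}
a_I=-\tfrac12h_I^{\alpha\beta}\wo_\alpha\wo_\beta,\qquad \wt L_I=L-a_I\pa_r .
\end{equation}
Note that $\wt L_It=1$, $\wt L_I\rho=a_I$ and $\wt L_I\omega=0$.

\begin{lem}\label{lem:frame}
Let $\psi=r^n\phi$. If $r\geq t/2$ and $|h_I|\leq1$, then
\begin{align}
\big|r^n\wt\Box_I\phi+(L+\tfrac12a_I\uL)\uL\psi-r^{-2}\Delta_\omega\psi\big|&\lesssim r^n\big(|h_I||\pb\pa\phi|+t^{-1}|h_I||\pa\phi|+t^{-2}|\phi|\big),\label{frame1}\\
\big|r^n\wt\Box_I\phi-2\wt L_I\pa_r\psi\big|&\lesssim t^{n-1}\big(t^{-1}+\rho^{-1}|h_I|\big)|Z^{\leq2}\phi| .\label{frame2}
\end{align}
\end{lem}

\begin{proof}
In polar coordinates, $r^n\Box\phi=-L\uL\psi+r^{-2}(\Delta_\omega-n(n-1))\psi$. The definition of $\pb$ gives
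\begin{equation}\label{hessian}
\pa_\alpha\pa_\beta\phi=\wo_\alpha\wo_\beta\pa_t^2\phi+O(|\pb\pa\phi|).
\end{equation}
Hence $h_I^{\alpha\beta}\pa_\alpha\pa_\beta\phi=-\frac12a_I\uL^2\phi+O(|h_I||\pb\pa\phi|)$. Commuting $r^n$ with $\uL^2$ proves \eqref{frame1}. Next, $\uL=L-2\pa_r$ yields
\[
(L+\tfrac12a_I\uL)\uL\psi=-2\wt L_I\pa_r\psi+(1+\tfrac12a_I)L^2\psi-2a_IL\pa_r\psi .
\]
The field $(t+r)L$ is a combination of the $\Gamma$ with coefficients depending only on $\omega$. Therefore $|L^2\psi|+r^{-2}|\Delta_\omega\psi|\lesssim t^{n-2}|Z^{\leq2}\phi|$. Also $|L\pa_r\psi|+r^n|\pb\pa\phi|\lesssim t^{n-1}\rho^{-1}|Z^{\leq2}\phi|$ by \eqref{Zest}. Now \eqref{frame2} follows from \eqref{frame1}.
\end{proof}

\section{Bootstrap assumptions}\label{sec:boot}
Fix
\[
N=N_0+12,\qquad\delta=\tfrac1{100},\qquad\eta=M_0\eps,
\]
where $M_0\geq1$ will be chosen in Section~\ref{sec:end}. Constants may depend on $N$, the coefficients and $u_0,u_1$, but not on $M_0$, $\eps$ or the time $T_*$ below. We always assume that $\eta$ is small in terms of these constants. By local existence theory, the solution exists on $[2,5]$ and satisfies
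\begin{equation}\label{local}
|Z^{\leq N+1}u|\lesssim\eps\qquad\text{for }2\leq t\leq5 .
\end{equation}
We assume that it exists on $[2,T_*]$ for some $T_*\geq5$, with
\begin{equation}\label{boot}
|Z^{\leq N-3}u|\leq\eta\,t^{-n+\delta}.
\end{equation}
Our aim is to replace $\eta$ by $\eta/2$ in \eqref{boot}. A first consequence of \eqref{boot} is
\begin{equation}\label{boot:h}
|Z^{\leq N-3}h_I|\lesssim\eta^pt^{-1+2\delta}.
\end{equation}

We will often meet products of derivatives of $u$ whose orders add up to at most $N+2$. In such a product, we select one factor of maximal order and call it the \emph{top factor}. All the other factors have order at most $(N+2)/2\leq N-5$. We also set
\[
D_k=|\pa Z^{\leq k}u|+\rho^{-1}|Z^{\leq k}u| .
\]

\begin{lem}\label{lem:F}
For $k\leq N$,
\begin{equation}\label{F1}
|Z^{\leq k}F|\lesssim\eta^pt^{-1+2\delta}\rho^{-1}|\pb Z^{\leq k}u|+\eta^pt^{-\frac32+3\delta}D_k .
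\end{equation}
For $j+k\leq N-4$,
\begin{equation}\label{F2}
t^n|\pa^j\Gamma^{\leq k}F|\lesssim\eta\,t^{-\frac32+4\delta}\rho^{-1-j}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{asu}, $F^I$ is a sum of terms of two kinds. The first is a monomial of degree $p-1$ in $u$ times a null form $Q(u^J,u^K)$. The second is $c(u)\pa u^J\pa u^K$ with $c(u)=O(|u|^p)$. Recall from \cite{Kl86,Ho97} that $|Q(\phi,\psi)|\lesssim|\pb\phi||\pa\psi|+|\pa\phi||\pb\psi|$, and that $ZQ(\phi,\psi)-Q(Z\phi,\psi)-Q(\phi,Z\psi)$ is again a null form.

Apply $Z^{\leq k}$ and let $B=\eta t^{-n+\delta}$. A factor other than the top one is $O(B)$. It is $O(B/\rho)$ if it carries a $\pa$, and $O(B/t)$ if it carries a $\pb$. So the first kind contributes $B^p(\rho^{-1}|\pb Z^{\leq k}u|+t^{-1}D_k)$, and the second contributes $B^{p+1}D_k$. This proves \eqref{F1}. Combining \eqref{F1} with \eqref{Zest} and \eqref{boot} gives \eqref{F2}.
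\end{proof}

\section{Approximate optical functions and lower-order pointwise estimates}\label{sec:lower}

\subsection{Construction of the $q_I$}
Let
\[
\D=\{4\leq t\leq T_*,\ 1\leq\rho\leq\tfrac12t^{1/2}\},\qquad\Dlow=\D\cap\{\rho=\tfrac12t^{1/2}\}.
\]
In $\D$ we have $r\geq t/2$. At the points with $\rho\geq1$ that lie outside $\D$, we have $\rho\geq\frac12t^{1/2}$.

By \eqref{boot:h}, $|a_I|\leq\frac18t^{-1/2}$, so $\wt L_I(\frac12t^{1/2}-\rho)>0$. The cone $\{\rho=1\}$ is a union of integral curves of $\wt L_I$. Thus the backward integral curve from a point of $\D$ stays in $\D$ until it meets $\Dlow$, which it does transversally. We may therefore define a smooth function $q_I$ by
\[
\wt L_Iq_I=0\ \text{ in }\D,\qquad q_I=\rho\ \text{ on }\Dlow .
\]
Differentiating along $\Dlow$ gives $-\pa_rq_I=(1-4t^{1/2}a_I)^{-1}$ there. Moreover, $\wt L_I\pa_rq_I=(\pa_ra_I)\pa_rq_I$. Hence $\pa_rq_I<0$ in $\D$, and the Jacobian $\kappa_I:=|\pa_rq_I|^{-1}$ satisfies
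\begin{equation}\label{kappa}
\wt L_I\kappa_I=-(\pa_ra_I)\kappa_I\ \text{ in }\D,\qquad\tfrac12\leq\kappa_I\leq\tfrac32\ \text{ on }\Dlow .
\end{equation}
Integrating $\wt L_I\rho=a_I$ gives $|\rho-q_I|\lesssim t^{2\delta}$. Consequently
\begin{equation}\label{qrho}
1\leq q_I\leq t^{1/2},\qquad\rho^{-1}\lesssim t^{2\delta}q_I^{-1}.
\end{equation}

\subsection{Lower-order estimates}

\begin{lem}\label{lem:first}
For $2\leq t\leq T_*$,
\begin{equation}\label{sharp}
|\pa u|\lesssim\eta t^{-n},\qquad|\pa h_I|\lesssim\eta^pt^{-1},\qquad|h_I|\lesssim\eta^p\rho\,t^{-1}.
\end{equation}
In $\D$ we also have, for every $I$,
\begin{equation}\label{upower}
|u|^{p-1}\lesssim(\eta t^{-n})^{p-1}q_I^{2\delta}.
\end{equation}
\end{lem}

\begin{proof}
Set $U=r^nu$. In $\D$, \eqref{frame2}, \eqref{boot}, \eqref{boot:h}, \eqref{F2} and \eqref{qrho} give
\begin{equation}\label{transport1}
|\wt L_I\pa_rU^I|\lesssim\eta t^{-\frac32+4\delta}\rho^{-1}+\eta t^{-2+3\delta}\lesssim\eta t^{-\frac32+6\delta}q_I^{-1}.
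\end{equation}
On $\Dlow$ we have $|\pa_rU^I|\lesssim\eta t^\delta\rho^{-1}\lesssim\eta q_I^{-1+2\delta}$. We integrate along $\wt L_I$ and use \eqref{recover} to get
\begin{equation}\label{duq}
|\pa_rU^I|+t^n|\pa u^I|\lesssim\eta\,q_I^{-1+2\delta}\qquad\text{in }\D .
\end{equation}

The bound \eqref{upower} is trivial if $d=3$. If $d=2$, the sign condition gives
\[
\wt L_I(\rho-q_I)=a_I=-\tfrac12G_I(\omega,u)+O(|u|^3)\leq C\eta^3t^{-\frac32+3\delta}.
\]
So $\rho\leq q_I+1\leq2q_I$ for every $I$. By \eqref{duq}, $|\pa_rU|\lesssim\eta\rho^{-1+2\delta}$. Integrating in $r$ from $\rho=1$ yields $|U|\lesssim\eta\rho^{2\delta}\lesssim\eta q_I^{2\delta}$, which is \eqref{upower}.

In $\D$ we now have $|\pa h_I|\lesssim\sum_J|u|^{p-1}|\pa u^J|\lesssim\eta^pt^{-1}\sum_Jq_J^{-1+4\delta}$. Outside $\D$, the first two bounds in \eqref{sharp} follow from \eqref{Zest}, \eqref{boot}, \eqref{boot:h} and $\rho\gtrsim t^{1/2}$. The third follows by integrating the second from $\rho=1$.
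\end{proof}

\begin{lem}\label{lem:second}
In $\D$ we have, for all $I$ and $J$,
\begin{equation}\label{Wq}
|W^I_J|\lesssim\eta^pt^{-1}q_I^{-3/2}|\pa_rq_I| .
\end{equation}
In particular, for fixed $t\geq4$ and $\omega$,
\begin{equation}\label{WL1}
\int_1^{\sqrt t/2}|W|\,d\rho\lesssim\eta^pt^{-1}.
\end{equation}
\end{lem}

\begin{proof}
We have $\wt\Box_I\pa_tu^I=\pa_tF^I-(\pa_th_I^{\alpha\beta})\pa_\alpha\pa_\beta u^I$. By \eqref{hessian} and $\pa_t=L-\pa_r$,
\[
-(\pa_th_I^{\alpha\beta})\pa_\alpha\pa_\beta u^I=2(\pa_ra_I)\pa_r\pa_tu^I+O\big(|\pa h_I||\pb\pa u|+|\pb h_I||\pa^2u|\big).
\]
Put $V=\pa_r(r^n\pa_tu^I)$ and apply \eqref{frame2} to $\pa_tu^I$. In $\D$ we obtain
\begin{align*}
|\wt L_IV-(\pa_ra_I)V|&\lesssim t^n\big(|\pa F|+|\pa h_I||\pb\pa u|+|\pb h_I||\pa^2u|\big)+t^{n-2}|Z^{\leq2}\pa u|\\
&\lesssim\eta\,t^{-\frac32+4\delta}\rho^{-2}.
\end{align*}
By \eqref{kappa} and \eqref{sharp}, $\kappa_I\lesssim t^{C\eta^p}\leq t^\delta$. Using \eqref{kappa} and \eqref{qrho}, we conclude that
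\[
|\wt L_I(\kappa_IV)|\lesssim\eta\,t^{-\frac32+9\delta}q_I^{-2}.
\]
On $\Dlow$, $|\kappa_IV|\lesssim\eta t^\delta\rho^{-2}\lesssim\eta q_I^{-2+2\delta}$. Hence $|\kappa_IV|\lesssim\eta q_I^{-2+2\delta}$ in all of $\D$. By \eqref{hessian} and \eqref{recover},
\[
t^n|\pa^2u^I|\lesssim|V|+\eta t^{-1+\delta}\rho^{-1}\lesssim\eta\,q_I^{-2+2\delta}\kappa_I^{-1}.
\]
In the last step we used $t^{-1+\delta}\rho^{-1}\lesssim t^{-\frac12+3\delta}q_I^{-2}$, which follows from \eqref{qrho}. Since $|W^I_J|\lesssim|u|^{p-1}|\pa^2u^I|$, \eqref{upower} gives \eqref{Wq}. To get \eqref{WL1}, use $q_I$ as the variable of integration for the entry $W^I_J$.
\end{proof}

\begin{rmk}\label{rmk:limit}
Once global existence is known, \eqref{transport1} can be integrated up to $t=\infty$. This gives continuous functions $\Psi^I$ such that $\pa_r(r^nu^I)=\Psi^I(q_I,\omega)+O(\eps t^{-2/5}q_I^{-1})$ in $\D$.
\end{rmk}

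\section{Energy estimates for the linearized system}\label{sec:linear}
In this section $h_I$ and $W^I_J$ are given admissible functions on $[2,T_*]\times\R^d$, with $h_I$ symmetric and $h_I^{00}=0$. They need not come from a solution of \eqref{qwe}. We put $\wt\Box_I=(m+h_I)^{\alpha\beta}\pa_\alpha\pa_\beta$ and keep the notation \eqref{def:L}. For a small number $\theta>0$, we assume the following.
\begin{enumerate}
\item[(H1)] $|\pa h_I|\leq\theta t^{-1}$, \ $|Z^{\leq1}h_I|\leq\theta t^{-1+\theta}\rho^{1/2}$, \ and \ $|Z^{\leq1}W|\leq\theta t^{-1+\theta}\rho^{-3/2}$.
\item[(H2)] For each $I$ there is a smooth function $q_I\geq1$ on $\D$ with $\wt L_Iq_I=0$ and $\pa_rq_I<0$, such that $|W^I_J|\leq\theta t^{-1}q_I^{-3/2}|\pa_rq_I|$ in $\D$ for all $J$.
\end{enumerate}
The first bound in (H1) implies $|h_I|\lesssim\theta\rho/t$. Define
\[
\N[\phi](t_1,t_2)=\sup_{t_1\leq t\leq t_2}\norm{\pa\phi(t)}+\Big(\int_{t_1}^{t_2}\norm{\rho^{-1}\pb\phi(t)}^2\,dt\Big)^{1/2}.
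\]

\begin{prop}\label{prop:linear}
Let $0<\gamma\leq\frac1{10}$. There are $\theta_0>0$ and $C_\gamma$, depending only on $\gamma$, $d$ and $M$, with the following property. Assume {\rm(H1)} and {\rm(H2)} with $\theta\leq\theta_0$. If $\phi=(\phi^I)$ is admissible and
\begin{equation}\label{lin}
\wt\Box_I\phi^I+(W\phi)^I=P^I,\qquad I=1,\dots,M,
\end{equation}
then, for $2\leq t\leq T_*$,
\[
\N[\phi](2,t)\leq C_\gamma t^\gamma\Big(\norm{\pa\phi(2)}+\int_2^t\norm{P(t')}\,dt'\Big).
\]
\end{prop}

\subsection{The estimate without a potential}
We begin with a version of Alinhac's ghost weight estimate \cite{Al01}. The weight is the same for all the metrics.

\begin{lem}\label{lem:energy}
For small $\theta$ and every admissible scalar function $\phi$,
\begin{align}
\N[\phi](t_1,t_2)&\lesssim\norm{\pa\phi(t_1)}+\int_{t_1}^{t_2}\big(\norm{\wt\Box_I\phi}+\theta t^{-1}\norm{\pa\phi}\big)\,dt,\label{energy1}\\
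\N[\phi](t_1,t_2)&\lesssim(t_2/t_1)^{C\theta}\Big(\norm{\pa\phi(t_1)}+\int_{t_1}^{t_2}\norm{\wt\Box_I\phi}\,dt\Big).\label{energy2}
\end{align}
\end{lem}

\begin{proof}
Let $g=m+h_I$ and $w=e^{1/\rho}$, so that $1\leq w\leq e$ on the support of $\phi$. Integration by parts gives
\begin{align*}
\frac d{dt}\int\Big(\phi_t^2+\sum_{i,j\geq1}g^{ij}\phi_i\phi_j\Big)w\,dx={}&\int\big(-2\phi_t\wt\Box_I\phi+O(|\pa h_I||\pa\phi|^2)\big)w\,dx\\
&+\int\big(g^{\alpha\beta}\phi_\alpha\phi_\beta w_t-2g^{\alpha\beta}\phi_t\phi_\alpha w_\beta\big)\,dx .
\end{align*}
The last integrand equals $-\rho^{-2}w\big(\sum_i(\pb_i\phi)^2+O(|h_I||\pa\phi|^2)\big)$, and $\rho^{-2}|h_I|\lesssim\theta/t$. This proves \eqref{energy1}. Gronwall's inequality then gives \eqref{energy2}.
\end{proof}

\subsection{A one-dimensional model}
Here $(\tau,\rho)$ are independent variables in the plane. Let $X=\pa_\tau+a(\tau,\rho)\pa_\rho$ be smooth on a strip
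\[
\mathcal S=\{0\leq\tau\leq\tau_1,\ \rho_-(\tau)\leq\rho\leq\rho_+(\tau)\}
\]
bounded by two integral curves $\rho_-<\rho_+$ of $X$. We assume $|\pa_\rho a|\leq\sigma$, where $0<\sigma\leq\frac12$. Let $\Lambda\geq0$. It is essential that no constant in this subsection depends on $\Lambda$, $\sigma$ or the size of the strip.

\begin{lem}\label{lem:signal}
Let $\psi$ be a smooth solution of $X\pa_\rho\psi+\Lambda e^{-\tau}\psi=0$ in $\mathcal S$ with $\psi(0,\cdot)=0$. Put $z(\tau)=\psi(\tau,\rho_-(\tau))$. Then
\[
|\psi(\tau,\rho)|^2\leq C(1+\tau)e^{4\sigma\tau}\int_0^\tau|z'(\tau')|^2\,d\tau'
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
Write $K(\tau)=\int_0^\tau|z'|^2$. Since $z(0)=0$, we have $z(\tau)^2\leq\tau K(\tau)$. If $\Lambda=0$, then $\psi=z$ and we are done. Otherwise we take $\zeta=1+\Lambda(\rho-\rho_-(\tau))$ as the space variable. The strip becomes $1\leq\zeta\leq\zeta_+(\tau)$, and
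\[
X=\pa_\tau+b\,\pa_\zeta,\qquad b|_{\zeta=1}=0,\qquad|b_\zeta|\leq\sigma,\qquad X\psi_\zeta+e^{-\tau}\psi=0 .
\]
In particular $|b|\leq\sigma\zeta$. Multiply the equation by $2\psi_\zeta$ and by $2X\psi$, and use $\pa_\zeta X\psi=X\psi_\zeta+b_\zeta\psi_\zeta$. The results are
\begin{align*}
X(\psi_\zeta^2)+\pa_\zeta(e^{-\tau}\psi^2)&=0,\\
X(e^{-\tau}\psi^2)+\pa_\zeta\big((X\psi)^2\big)&=-e^{-\tau}\psi^2+2b_\zeta\psi_\zeta X\psi .
\end{align*}
We add these identities with the weights $\zeta^{1-\sigma}$ and $\zeta^{-\sigma}$. Set
\[
\mathsf e=\zeta^{1-\sigma}\psi_\zeta^2+\zeta^{-\sigma}e^{-\tau}\psi^2,\qquad\mathsf f=\zeta^{1-\sigma}e^{-\tau}\psi^2+\zeta^{-\sigma}(X\psi)^2 .
\]
Then
\begin{align*}
X\mathsf e+\pa_\zeta\mathsf f={}&\frac b\zeta\Big((1-\sigma)\zeta^{1-\sigma}\psi_\zeta^2-\sigma\zeta^{-\sigma}e^{-\tau}\psi^2\Big)-\sigma\zeta^{-\sigma}e^{-\tau}\psi^2\\
&-\sigma\zeta^{-1-\sigma}(X\psi)^2+2b_\zeta\zeta^{-\sigma}\psi_\zeta X\psi .
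\end{align*}
The first line is at most $\sigma\mathsf e$. By Young's inequality, the second is at most $\sigma\zeta^{1-\sigma}\psi_\zeta^2$. Let $H(\tau)=\int_1^{\zeta_+(\tau)}\mathsf e\,d\zeta$. Both endpoints move with $X$, and $\mathsf f\geq0$. Hence
\[
H'=\int(X\mathsf e+b_\zeta\mathsf e)\,d\zeta\leq3\sigma H+e^{-\tau}z^2+|z'|^2 .
\]
Since $H(0)=0$ and $\int_0^\infty\tau e^{-\tau}d\tau=1$, we get $H(\tau)\leq2e^{3\sigma\tau}K(\tau)$.

If $\zeta\leq2e^\tau$, the Cauchy--Schwarz inequality gives
\[
|\psi(\tau,\zeta)-z(\tau)|^2\leq H\int_1^{2e^\tau}y^{\sigma-1}\,dy\lesssim(1+\tau)e^{\sigma\tau}H .
\]
If $\zeta\geq2e^\tau$, we use the interval $\mathcal J=[\zeta/2,\zeta]$. On it, $\norm{\psi}_{L^2(\mathcal J)}^2\leq\zeta^\sigma e^\tau H$ and $\norm{\psi_\zeta}_{L^2(\mathcal J)}^2\lesssim\zeta^{\sigma-1}H$. Therefore
\[
|\psi(\tau,\zeta)|^2\lesssim\zeta^{-1}\norm{\psi}_{L^2(\mathcal J)}^2+\norm{\psi}_{L^2(\mathcal J)}\norm{\psi_\zeta}_{L^2(\mathcal J)}\lesssim\zeta^\sigma(e^\tau/\zeta)^{1/2}H\leq e^{\sigma\tau}H,
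\]
because $\sigma\leq\frac12$. The two cases together prove the lemma.
\end{proof}

Now let $q$ be any smooth function on $\mathcal S$ with $Xq=0$ and $\pa_\rho q>0$. In the coordinates $(\tau,q)$, the strip is a rectangle $[0,\tau_1]\times[q_-,q_+]$. The Jacobian $\kappa=1/\pa_\rho q$ satisfies $X\kappa=(\pa_\rho a)\kappa$.

\begin{lem}\label{lem:source}
Let $0<\lambda<1$ and $\sigma\leq\lambda/12$. Suppose that $\psi\in C^{1,1}(\mathcal S)$ vanishes for $\tau=0$ and for $q=q_-$, and that $X\pa_\rho\psi+\Lambda e^{-\tau}\psi=S$ almost everywhere. Then
\[
\sup_q|\psi(\tau,q)|\leq C_\lambda\int_{q_-}^{q_+}\Big(\int_0^\tau e^{\lambda(\tau-\tau')}|(\kappa S)(\tau',y)|^2\,d\tau'\Big)^{1/2}dy .
\]
\end{lem}

\begin{proof}
In the coordinates $(\tau,q)$, the equation reads $\pa_\tau(\kappa^{-1}\pa_q\psi)+\Lambda e^{-\tau}\psi=S$. Thus
\[
\psi(\tau,q)=\int_{q_-}^q\kappa(\tau,y)\int_0^\tau\big(S-\Lambda e^{-\tau'}\psi\big)(\tau',y)\,d\tau'dy .
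\]
For every $S\in L^2$, this Volterra equation has a unique continuous solution, which depends linearly and continuously on $S$. By density, we may assume that $S$ is smooth and vanishes near $\tau=0$.

Suppose first that $S$ is supported in $0<\tau<2$. For $y\in[q_-,q_+)$, put
\[
z_y(\tau)=\kappa(\tau,y)\int_0^\tau S(\tau',y)\,d\tau',
\]
and let $\psi_y$ be the smooth solution on $\{q\geq y\}$ of
\[
\psi_y(\tau,q)=z_y(\tau)-\int_y^q\kappa(\tau,y')\int_0^\tau\Lambda e^{-\tau'}\psi_y(\tau',y')\,d\tau'dy' .
\]
By Fubini's theorem and uniqueness, $\psi(\tau,q)=\int_{q_-}^q\psi_y(\tau,q)\,dy$. Each $\psi_y$ satisfies the hypotheses of Lemma~\ref{lem:signal} on the strip $\{q\geq y\}$, with boundary value $z_y$.

Let $\mu(y)=\norm{(\kappa S)(\cdot,y)}_{L^2(0,\tau)}$. Since $z_y'=(\pa_\rho a)z_y+\kappa S$, we have $|z_y(\tau')|\leq\sqrt2e^{\sigma\tau'}\mu(y)$ for $\tau'\leq\tau$. It follows that $\norm{z_y'}_{L^2(0,\tau)}\leq2e^{\sigma\tau}\mu(y)$. Lemma~\ref{lem:signal} now gives
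\[
|\psi(\tau,q)|\lesssim(1+\tau)^{1/2}e^{3\sigma\tau}\int_{q_-}^{q_+}\mu(y)\,dy .
\]

In general, we split $S$ by a smooth partition of unity into pieces supported in $i<\tau<i+2$, for $i=0,1,\dots$. The solution generated by the $i$-th piece vanishes for $\tau\leq i$. Translating $\tau$ by $i$ replaces $\Lambda$ by $\Lambda e^{-i}$ and preserves the hypotheses. Hence
\[
|\psi(\tau,q)|\lesssim\int_{q_-}^{q_+}\sum_{0\leq i\leq\tau}(1+\tau-i)^{1/2}e^{3\sigma(\tau-i)}\norm{(\kappa S)(\cdot,y)}_{L^2(i,\min\{i+2,\tau\})}\,dy .
\]
Since $6\sigma\leq\lambda/2$, the Cauchy--Schwarz inequality in $i$ finishes the proof.
\end{proof}

We can now couple several families of characteristics.

\begin{lem}\label{lem:model}
Let $0<\lambda<1$, and let $\sigma>0$ be small in terms of $\lambda$ and $M$. Let
\[
\RR=\{0\leq\tau\leq\tau_1,\ 1\leq\rho\leq Re^{-\lambda\tau}\},\qquad Re^{-\lambda\tau_1}>1 .
\]
Suppose that $X_I=\pa_\tau+b_I\pa_\rho$, $y_I$ and $w^I_J$ are smooth on $\RR$ and satisfy
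\begin{gather*}
b_I|_{\rho=1}=0,\qquad|\pa_\rho b_I|\leq\sigma,\\
X_Iy_I=0,\qquad y_I\geq1,\qquad\pa_\rho y_I>0,\qquad|w^I_J|\leq\sigma y_I^{-3/2}\pa_\rho y_I .
\end{gather*}
Let $\psi\in C^{1,1}(\RR;\R^M)$ vanish for $\tau=0$ and for $\rho=1$, and assume that
\[
X_I\pa_\rho\psi^I+\Lambda e^{-\tau}\psi^I=\sum_Jw^I_J\psi^J+S^I\qquad\text{almost everywhere}.
\]
Then $|\psi(\tau,\rho)|\leq C_{\lambda,M}R^{1/2}e^{\lambda\tau}\norm{S}_{L^2(\RR)}$ in $\RR$.
\end{lem}

\begin{proof}
Let $B=\sup_\RR e^{-\lambda\tau}|\psi|$. Fix $I$ and a point $(\tau,\rho)\in\RR$ with $\rho>1$. Since $|b_I|\leq\sigma\rho$, the function $\rho e^{\lambda\tau}$ increases along $X_I$. So $\RR$ contains the strip between $\{\rho=1\}$ and the backward integral curve of $X_I$ from our point. We apply Lemma~\ref{lem:source} on this strip, with $q=y_I$.

The Jacobian cancels in the coupling term:
\[
\Big|\kappa\sum_Jw^I_J\psi^J\Big|(\tau',y)\leq\sigma y^{-3/2}e^{\lambda\tau'}B .
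\]
This term therefore contributes at most $C_\lambda\sigma e^{\lambda\tau}B$. For $S^I$, we use $\kappa(\tau',y)\leq e^{\sigma\tau}\kappa(0,y)$, $\int\kappa(0,y)\,dy\leq R$ and $\kappa\,dy=d\rho$. By the Cauchy--Schwarz inequality, its contribution is at most
\[
C_\lambda e^{(\lambda+\sigma)\tau/2}\int\kappa(0,y)^{1/2}\Big(\int_0^\tau\kappa|S^I|^2\,d\tau'\Big)^{1/2}dy\leq C_\lambda e^{\lambda\tau}R^{1/2}\norm{S}_{L^2(\RR)} .
\]
Summing over $I$ gives $B\leq C_{\lambda,M}\big(\sigma B+R^{1/2}\norm S_{L^2(\RR)}\big)$. For small $\sigma$, the first term is absorbed.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}
Put $\lambda=\gamma/10\leq\frac1{100}$. Implicit constants may depend on $\lambda$. The constants $C$ in exponents $C\theta$ depend only on $d$ and $M$, and we take $\theta$ so small that $C\theta\leq\lambda/4$ for each of them.

Let $T$ be large and let $T\leq T_1\leq\min\{T^2,T_*\}$. Set
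\[
E=\sup_{T\leq t\leq T_1}\norm{\pa\phi(t)},\qquad E_0=\norm{\pa\phi(T)}+\int_T^{T_1}\norm P\,dt .
\]
We claim that there is $T_0=T_0(\lambda,d,M)$ such that
\begin{equation}\label{window}
E\leq T^{5\lambda}E_0\qquad\text{whenever }T\geq T_0 .
\end{equation}

\subsubsection{Splitting the solution}
Write $\phi=\phi_0+\phi_1$ on $[T,T_1]$, where
\[
\wt\Box_I\phi_0^I=P^I,\qquad\wt\Box_I\phi_1^I=-(W\phi)^I,
\]
and $\phi_1$ has zero Cauchy data at $t=T$. Both functions are admissible. By (H1) and \eqref{hardy},
\begin{equation}\label{crude}
\norm{W\phi}+\norm{\pa(W\phi)}\lesssim\theta t^{-1+\theta}\norm{\pa\phi}.
\end{equation}
Thus $\phi_1$ gains a derivative. Indeed, $\wt\Box_I\pa\phi_1^I=-\pa(W\phi)^I+O(\theta t^{-1}|\pa^2\phi_1|)$, and the only nonzero second derivative of $\phi_1$ at $t=T$ is $\pa_t^2\phi_1=W\phi$. Lemma~\ref{lem:energy} and Gronwall's inequality give
\begin{equation}\label{split}
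\N[\phi_0](T,T_1)\lesssim T^{C\theta}E_0,\qquad\N[\phi_1](T,T_1)+\N[\pa\phi_1](T,T_1)\lesssim T^{C\theta}E .
\end{equation}
We extend $\phi_0$ and $\phi_1$ by zero to $t<T$. Then $\phi_1\in C^{1,1}$, and $\wt\Box_I\phi_1^I=-(W\phi_1)^I-(W\phi_0)^I$ almost everywhere.

\subsubsection{The equation near the light cone}
Let $v=(t+r)/2$ and $\tau=\ln(2v/T)$. In the coordinates $(\tau,\rho,\omega)$ we have $\pa_\tau=vL$ and $\pa_\rho=\frac12\uL$. Consider
\[
\RR=\big\{T/2\leq v\leq T_1-T^{2\lambda},\ 1\leq\rho\leq(T^3/v)^\lambda\big\}.
\]
This is a region as in Lemma~\ref{lem:model}, with $R=(2T^2)^\lambda$ and $e^{\tau_1}\leq2T$. In $\RR$ we have $\rho\leq2T^{2\lambda}$, $t=v+\rho/2\leq T_1$, and $t\sim r\sim v\gtrsim T$. Moreover, $\RR$ contains all points with $T\leq t\leq T_1-T^{2\lambda}$ and $1\leq\rho\leq T^\lambda$.

Let $\norm\cdot_\RR$ be the norm of $L^2(\RR\times\Sph,d\tau\,d\rho\,d\omega)$. Since $r^{2n}d\tau\,d\rho\,d\omega=v^{-1}dt\,dx$, \eqref{split} and \eqref{hardy} imply
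\begin{align}
\norm{r^nt^\theta\rho^{-1}\phi_0}_\RR&\lesssim T^\lambda E_0,\label{R0}\\
\norm{r^n(\rho^{-1}|\phi_1|+|\pa\phi_1|+|\pa^2\phi_1|)}_\RR&\lesssim T^\lambda E,\label{R1}\\
\norm{r^n\rho^{-1}(|\pb\phi_1|+|\pb\pa\phi_1|)}_\RR&\lesssim T^{-\frac12+\lambda}E .\label{R2}
\end{align}

Put $\psi=r^n\phi_1$. It vanishes for $\tau=0$, where $t<T$, and for $\rho=1$. Multiplying \eqref{frame1} by $v/2$, we obtain
\begin{equation}\label{cone}
(\pa_\tau+va_I\pa_\rho)\pa_\rho\psi^I-\frac1{2v}\Delta_\omega\psi^I=\frac v2(W\psi)^I+S^I,
\end{equation}
where
\[
|S|\lesssim r^n\big(t^\theta\rho^{-1}|\phi_0|+\rho|\pb\pa\phi_1|+\rho t^{-1}|\pa\phi_1|+t^{-1}|\phi_1|\big).
\]
Here we used $|h_I|\lesssim\rho/t$. We also used \eqref{tang} and $v|r^{-2}-v^{-2}|\lesssim\rho r^{-2}$ to change the coefficient of $\Delta_\omega$. By \eqref{R0}--\eqref{R2},
\begin{equation}\label{Sbound}
\norm S_\RR\lesssim T^\lambda E_0+T^{-\frac12+5\lambda}E .
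\end{equation}

\subsubsection{Freezing the angle}
Choose smooth functions $\chi_i$ on $\Sph$ such that $\sum_i\chi_i^2=1$, each $\chi_i$ is supported within distance $T^{-1/4}$ of a point $\omega_i$, the supports have bounded overlap, and $|\nabla_\omega^k\chi_i|\lesssim T^{k/4}$ for $k\leq2$. For $(\tau,\rho)\in\RR$, let $\pi_i(\tau,\rho)$ be the spacetime point with time $v$ and position $(v-\rho)\omega_i$. It lies in $\D$ when $T$ is large. Define
\[
b_{I,i}=v\,a_I\circ\pi_i,\qquad y_{I,i}=q_I\circ\pi_i,\qquad w_i=\tfrac v2\,W\circ\pi_i .
\]
By the chain rule,
\[
(\pa_\tau+b_{I,i}\pa_\rho)y_{I,i}=v(\wt L_Iq_I)\circ\pi_i=0,\qquad\pa_\rho y_{I,i}=|\pa_rq_I|\circ\pi_i,\qquad\pa_\rho b_{I,i}=-v(\pa_ra_I)\circ\pi_i .
\]
So (H1) and (H2) give the hypotheses of Lemma~\ref{lem:model} with $\sigma=C\theta$.

Let $\omega\in{\rm supp}\,\chi_i$. To pass from the point with coordinates $(\tau,\rho,\omega)$ to $\pi_i(\tau,\rho)$, one follows $-L$ for a time $\rho/2$ and then rotates by an angle at most $T^{-1/4}$. Both motions preserve $\rho$, and $\rho/t\lesssim T^{-1/4}$. Hence \eqref{Zest} and (H1) give
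\[
|va_I-b_{I,i}|\lesssim T^{-\frac14}t^\theta\rho^{1/2},\qquad|\tfrac v2W-w_i|\lesssim T^{-\frac14}t^\theta\rho^{-3/2}.
\]
In addition, by \eqref{tang},
\[
v^{-1}\big|[\Delta_\omega,\chi_i]\psi\big|\lesssim r^n\big(T^{\frac14}|\pb\phi_1|+T^{-\frac12}|\phi_1|\big)1_{{\rm supp}\,\chi_i}.
\]
It follows from \eqref{cone} that $\psi_i=\chi_i\psi$ solves
\begin{equation}\label{frozen}
(\pa_\tau+b_{I,i}\pa_\rho)\pa_\rho\psi_i^I-\frac{e^{-\tau}}T\Delta_\omega\psi_i^I=(w_i\psi_i)^I+S_i^I,
\end{equation}
where $S_i$ vanishes for $\omega\notin{\rm supp}\,\chi_i$ and
\[
|S_i|\lesssim|S|+T^{-\frac14+2\lambda}r^n\big(\rho^{-1}|\phi_1|+|\pa\phi_1|+|\pa^2\phi_1|\big)+T^{\frac14+2\lambda}r^n\rho^{-1}|\pb\phi_1| .
\]
By \eqref{R1}, \eqref{R2}, \eqref{Sbound} and the bounded overlap,
\begin{equation}\label{Sibound}
\Big(\sum_i\norm{S_i}_\RR^2\Big)^{1/2}\lesssim T^\lambda E_0+T^{-\frac14+3\lambda}E .
\end{equation}

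The coefficients of \eqref{frozen} do not depend on $\omega$. Expand $\psi_i$ in a real orthonormal basis of eigenfunctions of $-\Delta_\omega$. The coefficient of an eigenfunction with eigenvalue $\mu\geq0$ solves the system of Lemma~\ref{lem:model} with $\Lambda=\mu/T$. We apply that lemma, noting that $R^{1/2}e^{\lambda\tau}\lesssim T^{2\lambda}$. We then square, and sum over the eigenfunctions and over $i$. Parseval's identity, $\sum_i\chi_i^2=1$ and \eqref{Sibound} yield
\begin{equation}\label{trace}
\sup_{(\tau,\rho)\in\RR}\norm{\psi(\tau,\rho,\cdot)}_{L^2(\Sph)}\lesssim T^{3\lambda}E_0+T^{-\frac14+5\lambda}E .
\end{equation}

\subsubsection{Proof of \eqref{window}}
We estimate $\int_T^{T_1}\norm{W\phi}\,dt$. By (H1), \eqref{hardy} and \eqref{split}, we have the following three bounds.
\begin{itemize}
\item The term $W\phi_0$ contributes $O(T^{C\theta}E_0)$.
\item The part of $W\phi_1$ with $\rho\geq T^\lambda$ contributes $O(T^{C\theta-\lambda/2}E)$.
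\item The part of $W\phi_1$ with $t\geq T_1-T^{2\lambda}$ contributes $O(T^{C\theta-1+2\lambda}E)$.
\end{itemize}
The remaining points lie in $\RR$. For $T\leq t\leq T_1-T^{2\lambda}$, since $\rho^{-3}$ is integrable on $[1,\infty)$,
\[
\norm{1_{\rho\leq T^\lambda}W\phi_1(t)}\lesssim\theta t^{-1+\theta}\sup_\RR\norm\psi_{L^2(\Sph)} .
\]
We insert \eqref{trace} and apply \eqref{energy2} to \eqref{lin}. The result is
\[
E\lesssim T^{C\theta}\big(T^{3\lambda}E_0+T^{-\lambda/2}E\big)\leq T^{4\lambda}E_0+T^{-\lambda/4}E .
\]
For large $T$, this implies \eqref{window}.

\subsubsection{Iteration}
Fix $t_2\leq T_*$. For $t\leq t_2$, put
\[
\mathcal M(t)=\sup_{2\leq t'\leq t}\norm{\pa\phi(t')}+\int_2^{t_2}\norm P\,dt' .
\]
For $t\leq T_0^2$, \eqref{energy1}, \eqref{crude} and Gronwall's inequality give $\mathcal M(t)\lesssim\mathcal M(2)$. For $t\geq T_0^2$, we use \eqref{window} with $T=t^{1/2}$ and $T_1=t$. After enlarging $T_0$, it gives $\mathcal M(t)\leq t^{3\lambda}\mathcal M(t^{1/2})$. By iteration, $\mathcal M(t)\lesssim t^{6\lambda}\mathcal M(2)$. One more application of \eqref{energy2} and \eqref{crude} yields $\N[\phi](2,t_2)\lesssim t_2^{7\lambda}\mathcal M(2)$. Since $7\lambda<\gamma$, Proposition~\ref{prop:linear} is proved.\qed

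\section{Higher-order pointwise estimates}\label{sec:higher}
We return to the solution $u$ of Section~\ref{sec:boot}. To verify (H1) with a small $\theta$, we must replace the loss $t^\delta$ in \eqref{boot} by $t^{C\eta^p}$ near the light cone. Put $\nu=\frac18$, so that $2\delta<\nu$ and $p\nu\leq\frac14$.

\begin{prop}\label{prop:higher}
For $j+k\leq N-5$ and $2\leq t\leq T_*$,
\begin{equation}\label{higher}
|u_{j,k}|\lesssim\eta\,t^{-n+C\eta^p}\rho^{\nu-j}.
\end{equation}
\end{prop}

\begin{proof}
Where $\rho\geq\frac12t^{1/2}$, \eqref{Zest} and \eqref{boot} give
\begin{equation}\label{interior}
t^n|u_{j,k}|\lesssim\eta t^\delta\rho^{-j}\lesssim\eta\rho^{\nu-j}.
\end{equation}
It remains to work in $\D$. Fix $\omega$ and use $(t,\rho)$ as coordinates, so that $\wt L_I=\pa_t+a_I\pa_\rho$. Define
\[
A_{j,k}(t)=\eta+\int_1^{\sqrt t/2}\rho^{j-\nu}|\pa_r(r^nu_{j,k})|\,d\rho .
\]
We claim that
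\begin{equation}\label{Acontrols}
\sup_{1\leq\rho\leq\sqrt t/2}\rho^{j-\nu}t^n|u_{j,k}|+\int_1^{\sqrt t/2}\rho^{j-\nu}t^n|\pa u_{j,k}|\,d\rho\lesssim A_{j,k}(t).
\end{equation}
For the supremum with $j=0$, integrate $\pa_r(r^nu_{0,k})$ from $\rho=1$. For $j\geq1$, integrate from $\rho=\sqrt t/2$ and use \eqref{interior}. The bound for the integral follows from \eqref{recover} and $t^{n-1}|Z^{\leq1}u_{j,k}|\lesssim\eta t^{-1+\delta}\rho^{-j}$.

It is therefore enough to prove $A_{j,k}\lesssim\eta t^{C\eta^p}$, uniformly in $\omega$. We use induction on $j+2k$. Let $V=\pa_r(r^nu^I_{j,k})$. By \eqref{sharp}, $|\pa_\rho(a_I\rho^{j-\nu})|\lesssim\eta^pt^{-1}\rho^{j-\nu}$. Hence
\begin{equation}\label{L1transport}
\frac d{dt}\int_1^{\sqrt t/2}\rho^{j-\nu}|V|\,d\rho\leq C\eta^pt^{-1}A_{j,k}+\int_1^{\sqrt t/2}\rho^{j-\nu}|\wt L_IV|\,d\rho+C\eta t^{-1+\delta-\nu/2}.
\end{equation}
The last term bounds the flux $(\frac14t^{-1/2}-a_I)\rho^{j-\nu}|V|$ through $\Dlow$, where $|V|\lesssim\eta t^\delta\rho^{-j-1}$. By \eqref{frame2}, \eqref{comm}, \eqref{F2} and \eqref{sharp},
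\[
|\wt L_IV|\lesssim t^n\big(|W||u_{j,k}|+\eta^pt^{-1}|\pa u_{j,k}|+R_{j,k}\big)+\eta t^{-\frac32+4\delta}\rho^{-1-j}.
\]
Here the error in \eqref{frame2} is $O(\eta t^{-2+\delta}\rho^{-j})$, because $j+k+2\leq N-3$, and it is included in the last term.

By \eqref{WL1} and \eqref{Acontrols}, the first two terms contribute $O(\eta^pt^{-1}A_{j,k})$ to \eqref{L1transport}. In a product \eqref{regular}, we estimate the first $p$ factors by the induction hypothesis. For $p<i\leq l$, we use $|u_{j_i,k_i}|\lesssim\rho^{-j_i}$, which follows from \eqref{boot}. This gives
\begin{equation}\label{coefficient}
|u_{j_1,k_1}|\cdots|u_{j_l,k_l}|\lesssim\eta^pt^{-1+C\eta^p}\rho^{\frac14-(j-j_0)}.
\end{equation}
By \eqref{Acontrols} and the induction hypothesis, the product then contributes
\[
O\big(\eta^pt^{-1+C\eta^p}A_{j_0+1,k_0}\big)=O\big(\eta^{p+1}t^{-1+C\eta^p}\big).
\]
Summing over the components and over the products $\pa^j\Gamma^k$, we arrive at
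\[
A_{j,k}'\leq C\eta^pt^{-1}A_{j,k}+C\eta^{p+1}t^{-1+C\eta^p}+C\eta t^{-1-\frac1{20}},\qquad A_{j,k}(4)=\eta .
\]
Gronwall's inequality and $\eta^p\ln t\leq t^{\eta^p}$ complete the induction step. The base case is included, since $R_{0,0}=0$.
\end{proof}

It follows from \eqref{higher} that
\begin{equation}\label{Hcheck}
|Z^{\leq1}h_I|\lesssim\eta^pt^{-1+C\eta^p}\rho^{1/4},\qquad|Z^{\leq1}W|\lesssim\eta^pt^{-1+C\eta^p}\rho^{-7/4}.
\end{equation}
Together with \eqref{sharp} and \eqref{Wq}, this proves (H1) and (H2) with $\theta=C\eta^p$.

\section{End of the proofs of Theorems~\ref{thm:3d} and~\ref{thm:2d}}\label{sec:end}

\subsection{The energy bounds}
Set
\[
\gamma=\frac\delta{8(2N+1)},\qquad\gamma_{j,k}=4\gamma(1+j+2k).
\]
Then $\gamma_{j,k}\leq\delta/2$ for $j+k\leq N$, and $\gamma_{j',k'}\leq\gamma_{j,k}-4\gamma$ whenever $(j',k')\prec(j,k)$. We take $\eta$ so small that Proposition~\ref{prop:linear} applies with this $\gamma$, and that all exponents $C\eta^p$ below are at most $\gamma$. Define
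\[
\E=\max_{j+k\leq N}\ \sup_{2\leq t\leq T_*}t^{-\gamma_{j,k}}\N[u_{j,k}](2,t)<\infty .
\]
We will show that $\E\lesssim\eps+\eta^p\E$.

For the semilinear terms we use \eqref{F1}, \eqref{hardy}, and the Cauchy--Schwarz inequality on dyadic time intervals. They give
\begin{equation}\label{Fenergy}
\int_2^{T_*}\norm{Z^{\leq N}F}\,dt\lesssim\eta^p\E\sum_{i\geq1}2^{i(-\frac12+4\delta)}\lesssim\eta^p\E .
\end{equation}

Next we claim that, for $j+k\leq N$,
\begin{equation}\label{Renergy}
\norm{R_{j,k}(t)}\lesssim\eta^p\E\,t^{-1+\gamma_{j,k}-2\gamma}.
\end{equation}
Consider a product \eqref{regular}. Proposition~\ref{prop:higher} applies to every factor except the top one.

Suppose that the top factor is $u_{j_i,k_i}$ with $i\geq1$. There are at least $p$ other factors, and one of them contains two translations. Their product is thus $O(\eta^pt^{-1+\gamma}\rho^{-1})$. By \eqref{hardy}, $\norm{\rho^{-1}u_{j_i,k_i}}\lesssim\E t^{\gamma_{j,k}-4\gamma}$, which suffices.

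Suppose instead that the top factor is $\pa u_{j_0+1,k_0}$. Then \eqref{coefficient} holds, and $\norm{\pa u_{j_0+1,k_0}}\lesssim\E t^{\gamma_{j,k}-4\gamma}$. This suffices if $j_0<j$. If $j_0=j$, then $k_0<k$, and \eqref{Zest} gives
\[
\norm{\rho\,\pa u_{j+1,k_0}}\lesssim\norm{\pa u_{j,k_0+1}}+\norm{\pa u_{j,k_0}}\lesssim\E t^{\gamma_{j,k}}.
\]
By H\"older's inequality,
\[
\norm{\rho^{1/4}\pa u_{j+1,k_0}}\lesssim\norm{\pa u_{j+1,k_0}}^{3/4}\norm{\rho\,\pa u_{j+1,k_0}}^{1/4}\lesssim\E t^{\gamma_{j,k}-3\gamma}.
\]
This completes the proof of \eqref{Renergy}.

We now estimate $u_{j,k}$. If $j=0$ and $k\geq1$, we apply Proposition~\ref{prop:linear} to $\phi=\Gamma^ku$. By \eqref{comm}, \eqref{local}, \eqref{Fenergy} and \eqref{Renergy},
\[
\N[u_{0,k}](2,t)\lesssim t^\gamma\big(\eps+\eta^p\E\,t^{\gamma_{0,k}-2\gamma}\big)\leq t^{\gamma_{0,k}}(\eps+\eta^p\E).
\]
If $j\geq1$, the potential term is of lower order, since \eqref{Hcheck} gives
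\[
\norm{Wu_{j,k}}\lesssim\eta^pt^{-1+\gamma}\norm{\pa u_{j-1,k}}\lesssim\eta^p\E\,t^{-1+\gamma_{j,k}}.
\]
If $j=k=0$, it is absent. In both of these cases, \eqref{energy1}, \eqref{comm}, \eqref{sharp}, \eqref{Fenergy} and \eqref{Renergy} give
\[
\N[u_{j,k}](2,t)\lesssim\eps+\eta^p\E+\eta^p\E\int_2^t\tau^{-1+\gamma_{j,k}}\,d\tau\lesssim t^{\gamma_{j,k}}(\eps+\eta^p\E).
\]
Thus $\E\lesssim\eps+\eta^p\E$. For small $\eta$ we get $\E\lesssim\eps$, and by \eqref{hardy},
\begin{equation}\label{top}
\norm{D_N(t)}\lesssim\eps\,t^{\delta/2}\qquad\text{for }2\leq t\leq T_* .
\end{equation}

\subsection{Improving the constant in \eqref{boot}}
By \eqref{qwe} and \eqref{asu}, $|Z^{\leq N-1}\Box u|$ is bounded by a sum of products of at least $p+1$ factors $|\pa^{j_i}Z^{k_i}u|$, where $\sum j_i=2$ and $\sum k_i\leq N-1$. By \eqref{Zest}, the top factor is $O(\rho^{1-j_i}D_N)$, and each of the others is $O(\rho^{-j_i}|Z^{\leq N-5}u|)$. So \eqref{higher} gives
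\[
|Z^{\leq N-1}\Box u|\lesssim\rho^{-1}|Z^{\leq N-5}u|^pD_N\lesssim\eta^pt^{-1+\gamma}\rho^{-3/4}D_N .
\]
Since $\norm{1_{\rho\geq1}\rho^{-3/4}}\lesssim t^n$, \eqref{top} implies
\[
t^{-n}\norm{Z^{\leq N-1}\Box u(t)}_{L^1}\lesssim\eps\,t^{-1+\delta}.
\]
Let $\chi(t)$ be smooth, equal to $0$ for $t\leq3$ and to $1$ for $t\geq4$. We apply Lemma~\ref{lem:horm} to $\chi Z^{\leq N-3}u$, and we use \eqref{local} for $t\leq4$. We obtain
\[
|Z^{\leq N-3}u|\leq C_1\eps\,t^{-n+\delta}\qquad\text{for }2\leq t\leq T_*,
\]
where $C_1$ does not depend on $M_0$, $\eps$ or $T_*$.

Choose $M_0\geq2C_1$ so large that \eqref{boot} holds on $[2,5]$. Then choose $\eps_0$ so small that $\eta=M_0\eps$ meets all the smallness requirements above. We have proved \eqref{boot} with $\eta/2$ in place of $\eta$. A smooth solution can be continued as long as $u$ stays small and its derivatives of order at most two stay bounded; see \cite[Theorem 6.4.11]{Ho97}, whose proof applies to systems with diagonal principal part. By continuity, the solution is global, and all the estimates above hold for every $T_*$. In particular, \eqref{sharp} gives \eqref{main2}.

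\subsection{The proof of \eqref{main1}}
Now $M_0$ is fixed, so $\eta\sim\eps$. By \eqref{qwe}, \eqref{Zest} and \eqref{higher},
\[
|Z^{\leq N-7}\Box u|\lesssim\rho^{-2}|Z^{\leq N-5}u|^{p+1}\lesssim\eps^{p+1}t^{-1-n+C\eps^p}\rho^{-13/8}.
\]
Hence
\[
\norm{Z^{\leq N-7}\Box u}+t^{-n}\norm{Z^{\leq N-7}\Box u}_{L^1}\lesssim\eps^{p+1}t^{-1+C\eps^p}.
\]
We apply the energy inequality for $\Box$, and Lemma~\ref{lem:horm} with the same cutoff as before. Since $\eps^p\ln t\leq t^{\eps^p}$, we find
\[
\norm{\pa Z^{\leq N-7}u(t)}+t^n\norm{Z^{\leq N-9}u(t)}_{L^\infty}\lesssim\eps\,t^{C\eps^p}.
\]
As $N-9\geq N_0$, this is \eqref{main1}. The proofs of Theorems~\ref{thm:3d} and~\ref{thm:2d} are complete.

\end{document}
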